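\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\br}{\bm r}
\newcommand{\bl}{\bm l}
\newcommand{\be}{\bm e}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\wP}{\widetilde P}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
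\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Conditioning of random eigenbases]{Eigenvector decorrelation and the optimal conditioning of random eigenbases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that adding complex Gaussian noise of size $\delta$ to an arbitrary $N\times N$ contraction produces an eigenbasis with condition number at most $N/\delta$, up to a logarithmic factor. This improves the bound $N^{3/2}/\delta$ of Banks, Kulkarni, Mukherjee and Srivastava. The new bound is sharp up to logarithms, from small constant $\delta$ down to any inverse power of $N$. We also prove that the unit eigenvectors of a real or complex i.i.d.\ matrix, whose entries may be discrete, satisfy Bessel's inequality up to a factor $N^{o(1)}$. Both upper bounds rest on the decorrelation of eigenvectors that belong to different deformations of one random matrix.
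\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
A generic non-Hermitian matrix can be diagonalized, but its eigenvectors may be so close to linearly dependent that the diagonal form is of no use. The standard measure of this defect is the \emph{eigenvector condition number}
\[
\kappa_V(Z):=\inf\big\{\|V\|\,\|V^{-1}\| : V^{-1}ZV\text{ is diagonal}\big\}.
\]
It bounds the sensitivity of the spectrum and the norms of all spectral projections. Davies \cite{Dav} proposed to make it small by adding a random perturbation, and this step is now the basis of provably fast diagonalization algorithms \cite{BGKS}. In this paper we determine, up to logarithms, how well this regularization works.

More precisely, let $A$ be an arbitrary $N\times N$ matrix with $\|A\|\le1$, and let $\delta\in(0,1]$. Let $X^{\rm G}$ be a complex Ginibre matrix, i.e.\ its entries are independent centered complex Gaussians of variance $1/N$. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} proved that $\kappa_V(A+\delta X^{\rm G})$ is typically at most of order $N^{3/2}/\delta$. They showed that the power of $\delta$ is optimal, while the power of $N$ remained undetermined. Our first main result (Theorems~\ref{thm:upper} and~\ref{thm:lower}) is that the correct power is one:
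\begin{equation}\label{eq:intro1}
\frac{N}{\delta(\log N)^{12}}\lesssim \sup_{\|A\|\le1}\operatorname{median}\kappa_V(A+\delta X^{\rm G})\lesssim\frac N\delta\sqrt{\log (N/\delta)} .
\end{equation}
The upper bound holds for all $\delta\le 1$ and for a wide class of non-Gaussian noises. The lower bound holds for $N^{-C}\le\delta\le1/30$. For $N^{-C}\le\delta\le1/N$ it holds for \emph{every} random perturbation of norm at most $\delta$ whose law does not depend on $A$. In this range, therefore, no such perturbation is substantially better than the Gaussian one.

Our second main result (Theorem~\ref{thm:bessel}) concerns a real or complex matrix $X$ with i.i.d.\ entries, which need not have a density. Its unit right eigenvectors $\br_1,\dots,\br_N$ satisfy, with very high probability,
\begin{equation}\label{eq:intro2}
\sum_{i=1}^N|\av{\bv,\br_i}|^2\le N^{\xi}\|\bv\|^2\qquad\text{simultaneously for all }\bv\in\C^N,
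\end{equation}
for any fixed $\xi>0$. It follows that $\kappa_V(X)$ equals the condition number of the single worst eigenvalue, up to a factor $N^{\xi}$.

\subsection{Previous related results}
Let $\kappa_i$ denote the norm of the spectral projection of the eigenvalue $\lambda_i$. The bound of \cite{BKMS} combines an estimate of $\E\sum_i\kappa_i^2$ with the inequality
\begin{equation}\label{eq:frob}
\kappa_V^2\le N\sum\nolimits_i\kappa_i^2 .
\end{equation}
The estimates on the $\kappa_i$ were extended to real and non-Gaussian noise in \cite{BGKS2,JSS,EJ}. Since $\sum_i\kappa_i^2$ has order $N^2$ already for the Ginibre matrix \cite{BD,Fyo}, the route through \eqref{eq:frob} cannot give less than $N^{3/2}$. To our knowledge, no better bound valid for every $A$ has been published. Perturbations that are computed from $A$ pose a different problem, which we do not study; see \cite{Col} for a recent deterministic construction.

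Inequality \eqref{eq:frob} allows all eigenvectors to be parallel. To improve it we use an idea of Cipolloni, Erd\H{o}s, Henheik and Kolupaiev \cite{CEHK}. They proved that the squared overlap of bulk eigenvectors of two deformations $W+D_1$ and $W+D_2$ of one Wigner matrix is at most about $1/\Tr(D_1-D_2)^2$. Two eigenvectors of a non-Hermitian matrix $Z$ are null vectors of the two deformations $Z-\lambda_i$ and $Z-\lambda_j$, so the same principle suggests
\begin{equation}\label{eq:pair}
|\av{\br_i,\br_j}|^2\lesssim \frac1{N|\lambda_i-\lambda_j|^2}.
\end{equation}
This was proved for invariant ensembles by Benaych-Georges and Zeitouni \cite{BZ}. For i.i.d.\ matrices it was proved, up to a factor $N^\xi$, by Cipolloni, Erd\H{o}s and Xu \cite{CEX}. The feature we exploit is that the inverse square is integrable in the plane up to a logarithm.

Each main result needs something beyond \eqref{eq:pair}. For $A+\delta X^{\rm G}$ with general $A$, the bound \eqref{eq:pair} can fail. We show that a version weighted by $\kappa_i^2$ always holds (Proposition~\ref{prop:decor}), and that this version controls $\kappa_V$. For i.i.d.\ matrices, summing the overlaps along a row of the Gram matrix gives \eqref{eq:intro2} only with $N^{1/2+\xi}$ in place of $N^\xi$. The rest of the gain comes from cancellations among the overlaps.

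\subsection{Local laws in operator norm}
Let $G^z(\ii\eta)$ be the resolvent of the Hermitization of $X-z$. Local laws show that $\av{\bv,G^z(\ii\eta)\bv}$ is bounded for each deterministic unit vector $\bv$ when $\eta\gg1/N$. This cannot hold for all $\bv$ at once, because $\|G^z(\ii\eta)\|\sim1/\eta$ inside the unit disk. However, the exceptional directions decorrelate as $z$ varies. We prove that they disappear from the average over $z$. In the bulk the statement is
\begin{equation}\label{eq:intro3}
\Big\|\int\Im G^z(\ii\eta)\,\dd^2z\Big\|\le N^\xi,\qquad \eta\ge N^{-1+\epsilon},
\end{equation}
and Theorem~\ref{thm:law} gives a version that includes the edge. A subharmonicity argument then bounds each $\br_i\br_i^*$ by the part of this integral over a microscopic disk around $\lambda_i$.

\subsection{The method of characteristics}
We prove \eqref{eq:intro3} by the zigzag strategy \cite{CES,CEH,CEHK}. Its \emph{zig step} follows the resolvent along a characteristic flow while a Gaussian component is added; see \cite{HL,vSW} for the single resolvent case. Its \emph{zag step} removes that component by comparison.

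Here the flow is applied to a matrix instead of a scalar observable. The quadratic variation of the integral in \eqref{eq:intro3} involves a kernel of the form $\Tr G^{z_1}(G^{z_2})^*$. Decorrelation and the Schur test bound this variation by the integral itself, which closes the estimate. In the zag step we average over $\eta$ as well. All derivatives with respect to a matrix entry are then dominated by the quantity under study, and one comparison suffices.

\subsection*{Notations and conventions}
We write $\av B$ for the normalized trace of a square matrix, $\|B\|_{\HS}$ for its Hilbert--Schmidt norm and $\|B\|_p$ for its Schatten norm. Inequalities between Hermitian matrices are meant as quadratic forms. The disk with center $w$ and radius $r$ is $D(w,r)$. The constants in $\lesssim$ and $\sim$ may depend on parameters declared fixed.

An event holds \emph{with very high probability} if, for every fixed $D$, its complement has probability at most $N^{-D}$ for large $N$. We write $Y\prec Y'$ if $|Y|\le N^\xi Y'$ with very high probability for every fixed $\xi>0$, uniformly in all parameters. Our resolvent quantities are Lipschitz in the spectral parameters and H\"older in time, with polynomial constants. By a grid argument, bounds on them hold simultaneously for all values of these parameters. We use this without further comment.

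\section{Main results}

For a matrix $Z\in\C^{N\times N}$, $N\ge2$, with simple eigenvalues $\lambda_i$, let $\br_i$ and $\bl_i$ be unit vectors with $Z\br_i=\lambda_i\br_i$ and $\bl_i^*Z=\lambda_i\bl_i^*$. Put
\[
\Pi_i:=\frac{\br_i\bl_i^*}{\av{\bl_i,\br_i}},\qquad \kappa_i:=\|\Pi_i\|=\frac1{|\av{\bl_i,\br_i}|}.
\]

\subsection{First main result: Optimal smoothed analysis (Theorems \ref{thm:upper} and \ref{thm:lower})}

\begin{definition}
Let $\sigma>0$. A random matrix $Z\in\C^{N\times N}$ is \emph{$\sigma$-smooth} if it has a Lebesgue density $f$ such that $\log f(Z)+\|Z\|_{\HS}^2/\sigma^2$ is plurisubharmonic.
\end{definition}

\begin{example}
For every deterministic $A$, the matrix $A+\delta X^{\rm G}$ is $\sigma$-smooth with $\sigma^2=\delta^2/N$. More generally, suppose that the entries of $\sqrt N X$ are independent with density $e^{-U}$ on $\C$, where $U\in C^2$ and $\Delta U\le4\beta$. Then $A+\delta X$ is $\sigma$-smooth with $\sigma^2=\delta^2/(\beta N)$. The definition itself requires no independence.
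\end{example}

\begin{theorem}[Upper bound]\label{thm:upper}
If $Z$ is $\sigma$-smooth, then for all $L>0$ and $t\ge1$,
\[
\PP\big(\kappa_V(Z)\ge t,\ \|Z\|\le L\big)\le\frac{NL^2}{\sigma^2t^2}\big(2+\log(4Nt^2)\big).
\]
In particular, for $\|A\|\le1$ and $0<\delta\le1$,
\[
\PP\big(\kappa_V(A+\delta X^{\rm G})\ge t\big)\le\frac{16N^2}{\delta^2t^2}\big(2+\log(4Nt^2)\big)+\PP\big(\|X^{\rm G}\|>3\big).
\]
\end{theorem}

The last probability is exponentially small in $N$, so this gives the upper bound in \eqref{eq:intro1}. The lower bound is part (i) of the next theorem, which is proved in Appendix~\ref{app:lower}.

\begin{theorem}[Optimality]\label{thm:lower}
Fix $C_0\ge1$ and let $\delta\ge N^{-C_0}$. Suppose that either
\begin{itemize}
\item[(i)] $\delta\le1/30$ and $E=\delta X^{\rm G}$, or
\item[(ii)] $\delta\le1/N$ and $E$ is any random $N\times N$ matrix with $\|E\|\le\delta$.
\end{itemize}
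Then there is a deterministic $A\in\C^{N\times N}$ with $\|A\|\le1$, depending only on $\delta$ and the law of $E$, such that with very high probability
\[
\kappa_V(A+E)\gtrsim \frac{N}{\delta(\log N)^{12}} .
\]
\end{theorem}

\begin{remark}
We do not determine the power of the logarithm in \eqref{eq:intro1}. Theorem~\ref{thm:upper} does not cover real or discrete noise.
\end{remark}

\subsection{Second main result: Bessel's inequality (Theorem \ref{thm:bessel})}

\begin{assumption}\label{ass:iid}
The entries of $X$ are independent copies of $N^{-1/2}\chi$. Here $\chi$ is a real or complex random variable, not depending on $N$, with $\E\chi=0$, $\E|\chi|^2=1$ and $\E|\chi|^p\le C_p$ for all $p$. In the complex case we also assume $\E\chi^2=0$.
\end{assumption}

\begin{theorem}[Bessel's inequality]\label{thm:bessel}
Let $X$ satisfy Assumption~\ref{ass:iid}. List its eigenvalues with algebraic multiplicity, choose any unit right and left eigenvectors $\br_i,\bl_i$ for each, and put $R:=(\br_1,\dots,\br_N)$. Then
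\begin{equation}\label{eq:bessel}
\Big\|\sum_i\br_i\br_i^*\Big\|+\Big\|\sum_i\bl_i\bl_i^*\Big\|\prec1 .
\end{equation}
Consequently, on the event that the spectrum is simple,
\begin{equation}\label{eq:reduction}
\max_i\kappa_i\le\kappa_V(X)\le\|R\|\,\|R^{-1}\|\prec\max_i\kappa_i .
\end{equation}
\end{theorem}

Both sums in \eqref{eq:bessel} have normalized trace one, so the bound is optimal up to the factor $N^\xi$.

\section{Proofs of the main results: Decorrelation estimates}

\subsection{Decorrelation for arbitrary deformations: Proof of Theorem \ref{thm:upper}}
The class of $\sigma$-smooth matrices is invariant under unitary conjugation and under $Z\mapsto Z^*$. Such matrices have simple spectrum almost surely. If $\|B\|_{\HS}=1$, then $w\mapsto f(Z+wB)e^{|w|^2/\sigma^2}$ has a subharmonic logarithm, hence is subharmonic. Averaging it against the radial probability density $(\pi\sigma^2)^{-1}e^{-|w|^2/\sigma^2}$ gives
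\begin{equation}\label{eq:line}
f(Z)\le\frac1{\pi\sigma^2}\int_\C f(Z+wB)\,\dd^2w .
\end{equation}
A similar averaging is used for Coulomb gases in \cite{Tho}.

The next lemma is a directional form of the main estimate of \cite{BKMS}. Its proof follows their argument, together with the column argument of \cite{SST}.

\begin{lemma}\label{lem:wegner}
Let $Z$ be $\sigma$-smooth, of any size. For every deterministic vector $\by$ and Borel function $\phi\ge0$,
\[
\E\sum_i\phi(\lambda_i)\|\by^*\Pi_i\|^2\le\frac{\|\by\|^2}{\pi\sigma^2}\int\phi(z)\,\dd^2z .
\]
\end{lemma}

\begin{proof}
We may take $\by=\be_1$. Fix $z$ and condition on all columns of $Z$ but the first. Let $\bu$ be a unit vector orthogonal to the corresponding columns of $Z-z$. Almost surely, the first row of $(Z-z)^{-1}$ equals $\bu^*/\av{\bu,(Z-z)\be_1}$. By \eqref{eq:line} with $B=\bu\be_1^*$, the denominator has conditional density at most $1/(\pi\sigma^2)$. Hence
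\[
\PP\big(\|\be_1^*(Z-z)^{-1}\|>1/s\big)\le s^2/\sigma^2,\qquad s>0.
\]
Near $\lambda_i$ we have $\|\be_1^*(Z-z)^{-1}\|=\|\be_1^*\Pi_i\|/|z-\lambda_i|+O(1)$. Thus, for an open set $\Omega$,
\[
\liminf_{s\to0}\frac{\big|\{z\in\Omega:\|\be_1^*(Z-z)^{-1}\|>1/s\}\big|}{\pi s^2}\ge\sum_{\lambda_i\in\Omega}\|\be_1^*\Pi_i\|^2 .
\]
Fatou's lemma and Fubini's theorem prove the claim for $\phi=\mathbf 1_\Omega$. Outer regularity of Lebesgue measure extends it to Borel sets, and hence to all $\phi$.
\end{proof}

No local law is available for arbitrary $A$ and $\delta$. Instead, we obtain decorrelation from the fact that $\sigma$-smoothness survives conditioning on one eigenvector.

\begin{proposition}[Weighted eigenvector decorrelation]\label{prop:decor}
Let $Z$ be $\sigma$-smooth. For every Borel function $\phi\ge0$,
\begin{equation}\label{eq:decor}
\E\sum_{i\ne j}\phi(\lambda_i-\lambda_j)\,\frac{|\lambda_i-\lambda_j|^2}{\|Z\|^2}\,\kappa_i^2\,|\av{\br_i,\br_j}|^2\le\frac N{\pi\sigma^2}\int\phi(w)\,\dd^2w .
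\end{equation}
Moreover, $\PP(\min_{i\ne j}|\lambda_i-\lambda_j|\le s)\le N^2s^2/\sigma^2$ for all $s>0$.
\end{proposition}

For the Ginibre matrix, $\kappa_i^2\sim N=\sigma^{-2}$ typically, and \eqref{eq:decor} is an averaged form of \eqref{eq:pair}.

\begin{proof}
Choose $j$ uniformly at random, and choose $U$ uniformly among the unitary matrices whose first column is proportional to $\br_j$. Then
\[
Z=U\begin{pmatrix}\lambda_j&\by^*\\0&Z'\end{pmatrix}U^*,\qquad\|\by\|\le\|Z\| .
\]
We use the standard Jacobian formula for the partial Schur decomposition (see, e.g., \cite{Fyo}). It states that $(U,\lambda_j,\by,Z')$ has density proportional to $|\det(Z'-\lambda_j)|^2f(Z)$ with respect to the product of Haar and Lebesgue measures.

Fix $(U,\lambda_j,\by)$. Then $Z$ is a complex affine function of $Z'$, the difference $\|Z\|_{\HS}^2-\|Z'\|_{\HS}^2$ is constant, and $\log|\det(Z'-\lambda_j)|^2$ is plurisubharmonic. Therefore $Z'$ is conditionally $\sigma$-smooth.

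The eigenvalues of $Z'$ are the $\lambda_i$ with $i\ne j$. Call its spectral projections $\Pi_i'$. Taking the residue of the resolvent at $\lambda_i$ gives
\[
U^*\Pi_iU=\begin{pmatrix}0&\by^*\Pi_i'/(\lambda_i-\lambda_j)\\0&\Pi_i'\end{pmatrix}.
\]
The norm of the first row is $\|\br_j^*\Pi_i\|=\kappa_i|\av{\br_i,\br_j}|$, so
\[
|\lambda_i-\lambda_j|\,\kappa_i\,|\av{\br_i,\br_j}|=\|\by^*\Pi_i'\| .
\]
Now apply Lemma~\ref{lem:wegner} conditionally to $Z'$, with the function $\phi(\cdot-\lambda_j)$ and the vector $\by/\|\by\|$. (Terms with $\by=0$ vanish.) Multiplying by $N$ to account for the choice of $j$, we obtain \eqref{eq:decor}.

For the last claim, apply the lemma to $Z'$ with $\phi=\mathbf 1_{\overline{D(\lambda_j,s)}}$, sum over an orthonormal basis of vectors $\by$, and use $\|\Pi_i'\|_{\HS}\ge1$. The expected number of ordered pairs at distance at most $s$ is then at most $N(N-1)s^2/\sigma^2$.
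\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We use the classical balanced scaling \cite{Smi}: let $V$ have columns $\kappa_i^{1/2}\br_i$. The rows of $V^{-1}$ are then $\kappa_i^{1/2}\bl_i^*$, up to phases. With $S_r:=\sum_i\kappa_i\br_i\br_i^*$ and $S_l:=\sum_i\kappa_i\bl_i\bl_i^*$ we get
\begin{equation}\label{eq:balanced}
\kappa_V(Z)^2\le\|S_r\|\,\|S_l\|\le\tfrac12\big(\Tr S_r^2+\Tr S_l^2\big).
\end{equation}
Since $2\kappa_i\kappa_j\le\kappa_i^2+\kappa_j^2$,
\[
\Tr S_r^2\le\sum_i\kappa_i^2+\sum_{i\ne j}\kappa_i^2|\av{\br_i,\br_j}|^2 .
\]

Set $s:=L/(t\sqrt N)$. Let $\Xi$ be the event that $\|Z\|\le L$ and all eigenvalue gaps exceed $s$. We bound the first sum on $\Xi$ by Lemma~\ref{lem:wegner} with $\phi(z)=\mathbf 1(|z|\le L)$, summed over an orthonormal basis. We bound the second by \eqref{eq:decor} with $\phi(w)=|w|^{-2}\mathbf 1(s\le|w|\le2L)$, whose integral is $\pi\log(4Nt^2)$. This gives
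\[
\E\big[\mathbf 1_\Xi\Tr S_r^2\big]\le\frac{NL^2}{\sigma^2}\big(1+\log(4Nt^2)\big).
\]
The same bound for $S_l$ follows by passing to $Z^*$. A gap of size at most $s$ has probability at most $NL^2/(\sigma t)^2$. Markov's inequality and \eqref{eq:balanced} finish the proof. For the Gaussian statement take $L=4$.
\end{proof}

\subsection{Preliminaries on the Hermitization}
From here to the end of Section~\ref{sec:zag}, $X$ satisfies Assumption~\ref{ass:iid}. With $Y=X-z$ and $\eta>0$, put
\[
H^z:=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad G=G^z(\ii\eta):=(H^z-\ii\eta)^{-1}=\begin{pmatrix}\ii P&K^*\\K&\ii\wP\end{pmatrix},
\]
where
\[
P=\eta(YY^*+\eta^2)^{-1},\qquad\wP=\eta(Y^*Y+\eta^2)^{-1},\qquad K=(Y^*Y+\eta^2)^{-1}Y^* .
\]
The matrix $G$ is normal, $\Im G=\diag(P,\wP)$, and
\begin{equation}\label{eq:ward}
GG^*=\frac{\Im G}\eta,\qquad K^*K+P^2=\frac P\eta,\qquad KK^*+\wP^2=\frac{\wP}\eta .
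\end{equation}
The scalar inequality $(|h|+\eta)^{-1}\lesssim1+\int_{\eta\wedge1}^1(h^2+x^2)^{-1}\dd x$ also gives
\begin{equation}\label{eq:abs}
|G^z(\ii\eta)|\lesssim I+\int_{\eta\wedge1}^1\Im G^z(\ii x)\frac{\dd x}x .
\end{equation}

The deterministic approximation of $G$ is
\[
M=\begin{pmatrix}\ii\rho&-zu\\-\bar zu&\ii\rho\end{pmatrix},\qquad u=\frac1{\omega^2+|z|^2},\qquad\rho=\rho^z(\eta)=\omega u,
\]
where $\omega>0$ is the unique solution of $\eta=\omega(1-u)$. Thus $\omega=\eta+\rho$ increases with $\eta$, and $u,\rho\le1$. For $|z|\le2$ and $\eta\le3$ we have $u\sim1$, so
\begin{equation}\label{eq:rho}
\rho\sim\omega,\qquad\eta\sim\omega(\omega^2+|z|^2-1),\qquad\rho\lesssim(1-|z|^2)_+^{1/2}+\eta^{1/3}.
\end{equation}

We use the following known results.

\begin{proposition}[Inputs]\label{prop:inputs}
There is $\tau\in(0,1/10)$ such that the following holds for every fixed $\epsilon>0$. Items {\rm(a)} and {\rm(b)} are uniform in spectral parameters with $|z|\le1+\tau$, $\eta\le3$ and $N\eta\rho\ge N^\epsilon$. Items {\rm(a)--(c)} depend on $\chi$ only through the constants $C_p$.
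\begin{itemize}
\item[(a)] {\rm(Single resolvent law; \cite{AEK} and \cite[Section 3.1]{CEX}.)} For deterministic $B$ and unit vectors $\bx,\by$,
\[
|\av{(G-M)B}|\prec\frac{\|B\|}{N\eta},\qquad|\av{\bx,(G-M)\by}|\prec\sqrt{\frac\rho{N\eta}}+\frac1{N\eta}.
\]
\item[(b)] {\rm(Decorrelation; \cite[Sections 3.2--3.3]{CEX}.)} With $\rho_j=\rho^{z_j}(\eta_j)$,
\[
\av{\Im G^{z_1}(\ii\eta_1)\Im G^{z_2}(\ii\eta_2)}\prec\frac{\rho_1\rho_2}{|z_1-z_2|^2}.
\]
\item[(c)] {\rm(No outliers; \cite{AEK,AEKN}.)} With very high probability the spectral radius of $X$ is at most $1+N^{-1/2+\epsilon}$, and $\|(X-z)^{-1}\|\lesssim1$ for $1+\epsilon\le|z|\le2$.
\item[(d)] {\rm(Least singular value; \cite[Theorem 2.1]{TV}.)} For every $D$ there is $C$ such that $\PP(\|(X-z)^{-1}\|\ge N^C)\le N^{-D}$ for $|z|\le2$ and large $N$.
\end{itemize}
\end{proposition}

\subsection{Local law in operator norm: Proof of Theorem \ref{thm:bessel}}
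Fix a small $\epsilon>0$ and set $\nu:=N^{-1/2+\epsilon}$. For $|z|^2\le1+\nu$ define
\[
\varrho_z:=(1-|z|^2+2\nu)^{1/2},\qquad\eta_z:=\frac{\nu^2}{\varrho_z},
\]
and let $\mathcal D:=\{(z,\eta):|z|^2\le1+\nu,\ \eta_z\le\eta\le1\}$. Note that $\eta_z\le\varrho_z^3$. Treating the cases $1-|z|^2\ge\nu$ and $|1-|z|^2|\le\nu$ separately in \eqref{eq:rho}, we find that on $\mathcal D$
\begin{equation}\label{eq:domain}
\rho\sim\varrho_z+\eta^{1/3},\qquad N\eta\rho\gtrsim N^{2\epsilon},\qquad|1-|z|^2|\lesssim\rho^2 .
\end{equation}
Our basic object is the positive block diagonal matrix
\[
T(z)=\diag\big(T_1(z),T_2(z)\big):=I+\int_{\eta_z}^1\frac{\Im G^z(\ii\eta)}{\rho^z(\eta)}\,\frac{\dd\eta}\eta .
\]

\begin{theorem}[Local law in operator norm]\label{thm:law}
Under Assumption~\ref{ass:iid},
\begin{equation}\label{eq:lawa}
\Big\|\int_{|z|^2\le1+\nu}T(z)\,\dd^2z\Big\|\prec1 .
\end{equation}
Moreover, uniformly in $|z|^2\le1+\nu$,
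\begin{equation}\label{eq:lawb}
\av{T_1(z)T_2(z)}\prec\varrho_z^{-2}.
\end{equation}
\end{theorem}

The auxiliary bound \eqref{eq:lawb} says that the left and right singular vectors of $X-z$ are nearly orthogonal. Such estimates are known in the bulk \cite{CEHS} and at the edge \cite{CEX2,Osm}. We need one that is uniform in between, so we include a proof.

\begin{proof}[Proof of Theorem~\ref{thm:bessel}]
All statements below hold with very high probability. Put $r:=N^{-1/2-\epsilon}$. Let $|w|^2\le1+\nu/2$; by Proposition~\ref{prop:inputs}(c), this covers all eigenvalues. Keep $\eta:=\eta_w$ fixed and let $z$ vary in $D(w,7r)$. There $\varrho_z\sim\varrho_w$ and $\eta_z\sim\eta$. Restricting the integral that defines $T(z)$ to $[\eta_z,2\eta_z]$, we get
\begin{equation}\label{eq:GT}
\Im G^z(\ii\eta)\lesssim\varrho_wT(z).
\end{equation}
Let $B(z):=(X-z)^*(X-z)+\eta^2$ and $\mathcal L(z):=\log\det B(z)$. Differentiation, \eqref{eq:GT} and \eqref{eq:lawb} give
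\begin{equation}\label{eq:lap}
\partial_z\partial_{\bar z}\mathcal L=\Tr B^{-1}(I-YB^{-1}Y^*)=\Tr P\wP\le N^{1+\epsilon}.
\end{equation}

\emph{Step 1: One eigenvector.} Let $\bv$ be any unit vector, and let $U$ be an isometry from $\C^{N-1}$ onto $\bv^\perp$. By Cramer's rule,
\[
\av{\bv,B(z)^{-1}\bv}\det B(z)=\det\big(U^*B(z)U\big).
\]
Here $U^*B(z)U$ is the Gram matrix of $\binom{(X-z)U}{\eta U}$, which is holomorphic in $z$. By the Cauchy--Binet formula, its determinant is a sum of squared moduli of polynomials, so it has a subharmonic logarithm. Together with \eqref{eq:lap}, this shows that
\[
z\longmapsto\av{\bv,B(z)^{-1}\bv}\exp\big(N^{1+\epsilon}|z-w|^2\big)
\]
is subharmonic in $D(w,7r)$.

Take $w=\lambda_i$. Since $B(\lambda_i)\br_i=\eta^2\br_i$, we have $\br_i\br_i^*\le\eta^2B(\lambda_i)^{-1}$. The mean value inequality for every $\bv$, followed by \eqref{eq:GT}, yields
\begin{equation}\label{eq:one}
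\br_i\br_i^*\lesssim\frac{\eta_w\varrho_w}{r^2}\int_{D(\lambda_i,r)}T_2(z)\,\dd^2z=N^{4\epsilon}\int_{D(\lambda_i,r)}T_2(z)\,\dd^2z .
\end{equation}

\emph{Step 2: Overlap of the disks.} Let $w$ belong to a deterministic $r$-net of $\{|w|^2\le1+\nu/2\}$. Let $n_w$ be the number of eigenvalues in $D(w,3r)$, and let $s_j$ be the singular values of $X-w$. Apply Jensen's formula on $D(w,6r)$. Since $\log|\det(X-z)|^2\le\mathcal L(z)$, the bound \eqref{eq:lap} gives
\[
n_w\log4\le1+\mathcal L(w)-\log|\det(X-w)|^2=1+\sum_j\log\big(1+\eta^2/s_j^2\big).
\]
If $\min_js_j\ge N^{-C}$, the last sum is at most a constant times $(\log N)\,\eta\Tr P$. Hence $n_w\prec N^{2\epsilon}$ by Proposition~\ref{prop:inputs}(a) and (d). It follows that no point lies in more than $N^{3\epsilon}$ of the disks $D(\lambda_i,r)$.

\emph{Step 3: Summation.} Summing \eqref{eq:one} and using \eqref{eq:lawa} gives $\|\sum_i\br_i\br_i^*\|\le N^{8\epsilon}$. The left eigenvectors are the right eigenvectors of $X^*$. Since $\epsilon$ is arbitrary, \eqref{eq:bessel} follows.

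For \eqref{eq:reduction}, note that $\Pi_i=V\be_i\be_i^*V^{-1}$ for every suitably ordered diagonalizing matrix $V$, and that $R^{-1}=\diag(\av{\bl_i,\br_i}^{-1})(\bl_1,\dots,\bl_N)^*$.
\end{proof}

\section{Zigzag strategy: Proof of Theorem \ref{thm:law}}

Fix $t_0<1$ with $t_0^{-1/2}<1+\tau$. Let $X^0$ satisfy Assumption~\ref{ass:iid}, and let $\mathcal B$ be an independent matrix of standard Brownian motions, real or complex as $X^0$ is. Put
\[
X_t:=\sqrt{t_0}\,X^0+N^{-1/2}\mathcal B_{t-t_0},\qquad t\in[t_0,1].
\]

\begin{proposition}[Zig step]\label{prop:zig}
The bounds \eqref{eq:lawa} and \eqref{eq:lawb} hold for $X_1$.
\end{proposition}

\begin{proposition}[Zag step]\label{prop:zag}
Let $X,X'$ satisfy Assumption~\ref{ass:iid} in the same symmetry class, with $\E\chi^j\bar\chi^k=\E(\chi')^j(\bar\chi')^k$ for $j+k\le3$. Let $\Phi$ be either the matrix $\int T(z)\dd^2z$ or the scalar $\av{T_1(z)T_2(z)}$. Then, for every fixed integer $p\ge4$ and uniformly in $z$,
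\[
\E\Tr\Phi(X)^p\lesssim\E\Tr\Phi(X')^p .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Let $b$ be a Bernoulli variable with mean $t_0^3$, independent of $\chi$. Build $X^0$ from $\chi^0:=t_0^{-3/2}b\chi$. This variable has the same first and second moments as $\chi$, and its third moments are larger by the factor $t_0^{-3/2}$. Hence the entries of $X_1$ match those of $X$ up to order three.

Since $\|\Phi\|\le N^C$ deterministically, Proposition~\ref{prop:zig} bounds all moments of $\Phi(X_1)$. Proposition~\ref{prop:zag} transfers these bounds to $X$. Markov's inequality with large $p$ completes the proof.
\end{proof}

\section{Zig step: Proof of Proposition \ref{prop:zig}}

\subsection{Preliminaries on the characteristic flow}
Each $(z,\eta)\in\mathcal D$ labels a characteristic
\[
\eta_t:=\eta+(1-t)\rho=\omega(1-tu),
\]
along which $z,\omega,u,\rho$ and $M$ are constant. Let $H_t^z$ be the Hermitization of $X_t-z$, and let $G_t:=(H_t^z-\ii\eta_t)^{-1}$.

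The matrix $X_t/\sqrt t$ satisfies Assumption~\ref{ass:iid} uniformly in $t$. At the parameters $(z/\sqrt t,\eta_t/\sqrt t)$, its deterministic approximation is $\sqrt tM$. After this rescaling, Proposition~\ref{prop:inputs} therefore applies to $G_t$, with the time independent approximation $M$. By \eqref{eq:domain},
\begin{equation}\label{eq:int}
\int_{t_0}^1\frac{\dd t}{N\eta_t^2}\le\frac1{N\eta\rho}\lesssim N^{-2\epsilon},\qquad\int_{t_0}^1\frac\rho{\eta_t}\,\dd t\lesssim\log N .
\end{equation}

At the initial time we have $\eta_{t_0}\sim\rho$, and with very high probability
\begin{equation}\label{eq:init}
\|\Im G_{t_0}\|\lesssim\rho .
\end{equation}
Indeed, if $|z|^2\le(1+t_0)/2$, then $\rho\sim1$ and the bound $\|G_{t_0}\|\le1/\eta_{t_0}$ suffices. Otherwise $\|(X_{t_0}-z)^{-1}\|\lesssim1$ by Proposition~\ref{prop:inputs}(c), so $\|\Im G_{t_0}\|\lesssim\eta_{t_0}$.

We now drop the time index from $G$ and its blocks. It\^o's formula gives
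\begin{equation}\label{eq:ito}
\dd G=-G\,\dd H\,G+G\mathcal EG\,\dd t,\qquad\mathcal E:=\ii(\av P-\rho)+\frac{\mathbf 1_{\rm real}}N\begin{pmatrix}0&K^{\mathsf T}\\\overline K&0\end{pmatrix},
\end{equation}
where the last term is present only for real matrices. The single resolvent law gives $\|\mathcal E\|\prec1/(N\eta_t)$. By \eqref{eq:ward} we conclude that, with very high probability for any fixed $\xi>0$,
\begin{equation}\label{eq:itoim}
\dd\Im G=-\big(\Im G\,\dd H\,G+G^*\dd H\Im G\big)+\mathcal R\,\dd t,\qquad\pm\mathcal R\le\frac{N^\xi}{N\eta_t^2}\Im G .
\end{equation}

\subsection{The operator norm: Proof of \eqref{eq:lawa} for $X_1$}
Split $\mathcal D$ into $O(\log^2N)$ sets, on each of which $\eta$ and $\rho$ vary by at most a factor of two. Fix one such set $\mathcal D'$, with the measure $\dd\mu=\dd^2z\,\dd\eta/\eta$. In estimates, $\rho$ and $\eta_t$ stand for their values at any point of $\mathcal D'$. It suffices to prove $\|S_1\|\prec1$, where
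\[
S_t:=\int_{\mathcal D'}\frac{\Im G_t}\rho\,\dd\mu .
\]
Decorrelation enters through the following lemma. Subscripts $1,2$ on resolvents refer to two labels at the same time $t$.

\begin{lemma}\label{lem:kernel}
Uniformly in $t$ and in the first label in $\mathcal D'$, we have $\int_{\mathcal D'}\av{|G_1||G_2|}\,\dd\mu_2\prec\rho^2$.
\end{lemma}

\begin{proof}
Let $d:=|z_1-z_2|$. We claim that
\begin{equation}\label{eq:kernel}
\av{|G_1||G_2|}\prec\frac{\rho^2}{d^2+N^{-1}}+\frac1d .
\end{equation}
Apply \eqref{eq:abs} to both factors. The terms containing $I$ are $\prec1$ by the single resolvent law. It remains to consider two imaginary parts at heights $x_j\in[\eta_{j,t},1]$.

Let $x:=x_1\vee x_2$ and $b:=\rho+x^{1/3}$. By \eqref{eq:rho} and \eqref{eq:domain}, the densities at $(z_j/\sqrt t,x_j/\sqrt t)$ are $\gtrsim\rho$ and $\lesssim b$. We use Proposition~\ref{prop:inputs}(b), or else the norm bound $1/x$ on one factor and the single resolvent law on the other. This gives
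\[
\av{\Im G^{z_1}(\ii x_1)\Im G^{z_2}(\ii x_2)}\prec\min\{b^2/d^2,\ b/x\}.
\]
If $x\le\rho^3$, then $b\sim\rho$ and $b/x\lesssim N\rho^2$, which gives the first term in \eqref{eq:kernel}. If $x>\rho^3$, then $b^3\sim x$, and the geometric mean of the two bounds is $\lesssim1/d$. This proves \eqref{eq:kernel}.

By \eqref{eq:domain}, $z_2$ lies in an annulus of width $O(\rho^2)$ around the unit circle. The right side of \eqref{eq:kernel} has integral $O(\rho^2\log N)$ over this annulus.
\end{proof}

Write $\dd S\,\dd S=\Gamma\,\dd t$, and put $J_{ij}:=\int\rho^{-1}\Im G\,\be_i\be_j^*G\,\dd\mu$ for $i,j\le2N$. By \eqref{eq:itoim}, for every vector $\bv$,
\begin{align*}
\av{\bv,\Gamma\bv}&\lesssim\frac1N\sum_{i,j}\big(\|J_{ij}\bv\|^2+\|J_{ij}^*\bv\|^2\big)\\
&=2\iint\frac{\av{\Im G_1\Im G_2}\av{G_1\bv,G_2\bv}+\av{G_1G_2^*}\av{\Im G_1\bv,\Im G_2\bv}}{\rho_1\rho_2}\,\dd\mu_1\dd\mu_2 .
\end{align*}
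By spectral decomposition, both traces are at most $\av{|G_1||G_2|}$ in modulus. Both scalar products are at most $\|G_1\bv\|^2+\|G_2\bv\|^2$ in modulus. Lemma~\ref{lem:kernel} and \eqref{eq:ward} now give, with very high probability,
\begin{equation}\label{eq:Gamma}
\Gamma\le N^\xi\int G^*G\,\dd\mu\lesssim N^\xi\frac\rho{\eta_t}S_t .
\end{equation}

We conclude as in the trace moment proof of the noncommutative Khintchine inequality (see, e.g., \cite{Tro}). For $S\ge0$ and Hermitian $B$, we have $\Tr S^kBS^{p-2-k}B\le\Tr S^{p-2}B^2$. Hence the It\^o correction to $\Tr S_t^p$ is at most $\binom p2\Tr S_t^{p-2}\Gamma$.

Let $y(t):=(1+\E\Tr S_t^p)^{1/p}$, so that $\E\Tr S_t^{p-1}\le(2N)^{1/p}y^{p-1}$. Exceptional events are negligible because $\|G\|\le N$. From \eqref{eq:itoim}, \eqref{eq:Gamma} and \eqref{eq:init} we get
\[
y'(t)\lesssim\frac{N^\xi}{N\eta_t^2}\,y(t)+N^{\xi+1/p}\frac\rho{\eta_t},\qquad y(t_0)\lesssim N^{1/p}.
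\]
For $\xi<\epsilon$, Gronwall's lemma and \eqref{eq:int} give $y(1)\lesssim N^{\xi+1/p}\log N$. Since $p$ and $\xi$ are arbitrary, $\|S_1\|\prec1$. \qed

\subsection{Left and right singular vectors: Proof of \eqref{eq:lawb} for $X_1$}
Fix $z$, so that characteristics are labeled by $\eta\in[\eta_z,1]$. The quantities $\omega$, $\eta_t$ and
\[
a_t:=\eta_t/\rho=\omega^2+|z|^2-t\lesssim1
\]
all increase with the label. For two labels put
\[
F_t:=\frac{\av{P_1\wP_2}}{\rho_1\rho_2}.
\]
Fix $\zeta>0$ and let $\Lambda:=N^\zeta\varrho_z^{-2}$. Let $t_*$ be the first time at which $F_t=\Lambda$ for some pair of labels, with $t_*:=1$ if there is no such time. By \eqref{eq:init}, $F_{t_0}\lesssim1$. We show that $F_{t_*}\le\Lambda/2$ for all pairs, with very high probability. This forces $t_*=1$. Integrating over both labels then gives \eqref{eq:lawb}, the terms with an identity factor being $\prec1$ by the single resolvent law.

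Below, $t\le t_*$, and we often omit $t$ from $\eta_{j,t}$ and $a_{j,t}$. We bound martingales by the square root of their quadratic variation, which is valid in the sense of $\prec$ by the exponential martingale inequality.

\emph{Step 1: The trace of $K$.} Let $X_t-z=\sum_js_j\bu_j\bv_j^*$ be a singular value decomposition. The Cauchy--Schwarz inequality, \eqref{eq:ward} and $\av P\lesssim\rho$ give
\begin{equation}\label{eq:cs}
|\av{\wP K}|\le\frac1N\sum_j\frac{\eta_ts_j|\av{\bu_j,\bv_j}|}{(s_j^2+\eta_t^2)^2}\le\av{P\wP}^{1/2}\av{K^*K}^{1/2}\lesssim\rho\sqrt{\Lambda/a_t}.
\end{equation}
With $\mathsf F:=\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)$ we have
\[
\Tr G\mathsf F=\Tr K,\qquad\Tr G^2\mathsf F=2\ii\Tr\wP K,\qquad\|G\mathsf FG\|_{\HS}^2=\eta_t^{-2}\Tr P\wP .
\]
By \eqref{eq:ito}, the quadratic variation of $\av K$ therefore has rate $O(\rho^2\Lambda/(N\eta_t)^2)$. Its drift $N^{-1}\Tr\mathcal EG\mathsf FG$ is $\prec(N\eta_t)^{-1}\rho\sqrt{\Lambda/a_t}$. For the scalar part of $\mathcal E$ this is \eqref{eq:cs}. The other part contributes $O(N^{-2}\|K\|_{\HS}\|G\mathsf FG\|_{\HS})$, which obeys the same bound.

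Initially, $|\av K+\bar zu|\prec1/(N\rho)\lesssim\sqrt\Lambda/N$. Integrating in time, we obtain
\begin{equation}\label{eq:k}
|\av K+\bar zu|\prec N^{-1}\sqrt{\Lambda/a_t}.
\end{equation}

\emph{Step 2: The equation for $F$.} The martingale parts of $\dd P$ and $\dd\wP$ are
\[
-(P\,\dd X\,K+K^*\dd X^*P)\qquad\text{and}\qquad-(K\,\dd X\,\wP+\wP\,\dd X^*K^*).
\]
By \eqref{eq:ward},
\[
\|K_1\wP_2P_1\|_{\HS}^2\le\eta_1^{-2}\Tr(P_1\wP_2)^2\le\eta_1^{-2}(\Tr P_1\wP_2)^2,
\]
and $\|\wP_2P_1K_2\|_{\HS}^2$ obeys the same bound with $\eta_2$ in place of $\eta_1$. So the quadratic variation of $F$ has rate $O(F^2N^{-1}(\eta_1^{-2}+\eta_2^{-2}))$. By \eqref{eq:itoim}, the drifts of $P_1$ and $\wP_2$ contribute $\prec FN^{-1}(\eta_1^{-2}+\eta_2^{-2})$.

In the cross variation $\av{\dd P_1\dd\wP_2}$, the pairings of $\dd X$ with $\dd X^*$ give
\[
2\Re\big[\av{K_1\wP_2}\av{K_2^*P_1}\big]=2\eta_1\eta_2|W_{12}|^2,
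\]
where
\begin{equation}\label{eq:W}
W_{12}:=\frac1N\sum_j\frac{s_j\av{\bu_j,\bv_j}}{(s_j^2+\eta_1^2)(s_j^2+\eta_2^2)},\qquad(\eta_2^2-\eta_1^2)W_{12}=\av{K_1}-\av{K_2}.
\end{equation}
In the real case the remaining pairings add at most
\[
2N^{-2}\|K_1K_2\|_{\HS}\|\wP_2P_1\|_{\HS}\le\frac{2\av{P_1\wP_2}}{N\eta_1\eta_2}.
\]
Using \eqref{eq:int}, we conclude that with very high probability
\begin{equation}\label{eq:F}
F_{t_*}\le C+N^{-\epsilon/2}\Lambda+2\int_{t_0}^{t_*}a_1a_2|W_{12}|^2\,\dd t .
\end{equation}

\emph{Step 3: The bound on $W_{12}$.} The integrand is symmetric, so assume $\eta_1\le\eta_2$. We claim that with very high probability
\begin{equation}\label{eq:Wbound}
a_1a_2|W_{12}|^2\lesssim\frac1{(1-t+\varrho_z^2)^2}+\frac{N^{-\epsilon}\Lambda}{a_2}.
\end{equation}

Put $h:=N^{-\epsilon}$, and suppose first that $\eta_2-\eta_1\ge h\eta_2$. We insert \eqref{eq:k} into the second identity in \eqref{eq:W}. For the deterministic part, $u_1-u_2=u_1u_2(\omega_2^2-\omega_1^2)\sim\rho_2(\omega_2-\omega_1)$, and
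\[
\eta_2-\eta_1=(\omega_2-\omega_1)(1-tu_1)+t\omega_2(u_1-u_2)\gtrsim(\omega_2-\omega_1)(1-t+\rho_2^2).
\]
Thus $(u_1-u_2)/(\eta_2^2-\eta_1^2)\lesssim a_2^{-1}(1-t+\varrho_z^2)^{-1}$, which gives the first term in \eqref{eq:Wbound}. The error in \eqref{eq:k} contributes
\[
\prec a_1a_2\frac{\Lambda}{N^2a_1h^2\eta_2^4}=\frac\Lambda{a_2(hN\eta_2\rho_2)^2}\lesssim\frac{N^{-2\epsilon}\Lambda}{a_2}.
\]

Now suppose that $\eta_2-\eta_1<h\eta_2$. As the label varies, $\eta_t$ ranges over an interval containing $[1/2,1]$. We can therefore choose a third label with $|\eta_3-\eta_2|=2h\eta_2$ at time $t$. Since $\eta_t\sim\omega a_t$ and both factors are monotone, $a_3\sim a_2$. The previous case applies to $W_{32}$. The definition in \eqref{eq:W} and \eqref{eq:cs} give
\[
|W_{12}-W_{32}|\lesssim h\,\frac{\rho_2}{\eta_2}\sqrt{\Lambda/a_2},\qquad\text{so}\qquad a_2^2|W_{12}-W_{32}|^2\lesssim\frac{h^2\Lambda}{a_2}.
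\]
This proves \eqref{eq:Wbound}.

Finally, \eqref{eq:F}, \eqref{eq:Wbound} and \eqref{eq:int} yield $F_{t_*}\lesssim\varrho_z^{-2}+N^{-\epsilon/2}\Lambda$. Hence $F_{t_*}\le\Lambda/2$ for large $N$. \qed

\section{Zag step: Proof of Proposition \ref{prop:zag}}\label{sec:zag}

Write $\ell:=\log N$. Let $\partial^k$ denote any derivative of order $k$ in $\Re y$ and $\Im y$.

\begin{lemma}[Domination of derivatives]\label{lem:dom}
With very high probability there are $Q_{ab}\ge0$, of the same size as $\Phi$, such that for all $a,b\le N$, $1\le k\le4$ and $|y|\le N^{-1/4}$,
\[
\pm\partial^k\Phi(X+y\be_a\be_b^*)\le Q_{ab}\le\ell^5\Phi(X),\qquad\frac1{N^2}\sum_{a,b}Q_{ab}\le N^{-\epsilon}\Phi(X).
\]
\end{lemma}

\begin{proof}
Let $V:=(\be_a,\be_{N+b})\in\C^{2N\times2}$ and $\Delta:=\left(\begin{smallmatrix}0&y\\\bar y&0\end{smallmatrix}\right)$. By Proposition~\ref{prop:inputs}(a), on $\mathcal D$ we have $\|V^*GV\|\lesssim1$ and $\|V^*\Im GV\|\lesssim\rho$. The resolvent for the perturbed matrix is
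\[
G^y=(I-GV\Theta V^*)G,\qquad\Theta:=\Delta(I+V^*GV\Delta)^{-1}.
\]
The matrix $\Theta$ and its first four derivatives are bounded. By \eqref{eq:ward},
\[
\Im G^y=(I-GV\Theta V^*)\Im G\,(I-GV\Theta V^*)^* .
\]
Consequently $|\av{\bv,\partial^k\Im G^y\,\bv}|\lesssim\|V^*G^*\bv\|\,\|V^*\Im G\,\bv\|+\rho\|V^*G^*\bv\|^2$ for every $\bv$. Dividing by $\rho$ and integrating gives
\[
\pm\partial^kT^y(z)\le Q(z):=C\int_{\eta_z}^1\big(GVV^*G^*+\rho^{-2}\Im G\,VV^*\Im G\big)\frac{\dd\eta}\eta .
\]

We have $\Im G\,VV^*\Im G\le\|V^*\Im GV\|\Im G\lesssim\rho\Im G$. Normality of $G$ and \eqref{eq:abs} give $GVV^*G^*\le\|V^*|G|V\|\,|G|\lesssim\ell\,T(z)$. Hence $Q(z)\lesssim\ell^2T(z)$, and in particular $T^y(z)\le2T(z)$.

The average of $VV^*$ over $a,b$ is $I/N$. By \eqref{eq:ward}, the integrand of $Q(z)$ therefore has average at most $2(N\eta\rho)^{-1}\Im G/\rho$. So the average of $Q(z)$ is $\lesssim N^{-2\epsilon}T(z)$.

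For $\Phi=\int T\,\dd^2z$, take $Q_{ab}:=\int Q(z)\dd^2z$. For $\Phi=\av{T_1T_2}$, let $Q_1,Q_2$ be the diagonal blocks of $Q(z)$, and take
\[
Q_{ab}:=C\ell^2\big(\av{Q_1T_2}+\av{T_1Q_2}\big).
\]
This choice works by the Leibniz rule, because $\pm B\le S$ and $\pm B'\le S'$ imply $|\Tr BB'|\le\Tr SS'$.
\end{proof}

We need two elementary facts. If $\pm B\le Q$, then $\|B\|_p\le\|Q\|_p$. If $0\le Q\le S$, then $\Tr Q^p\le\Tr QS^{p-1}$. Both follow from Jensen's inequality, applied in an eigenbasis of $B$ and of $Q$, respectively.

On the event of Lemma~\ref{lem:dom}, the second fact gives
\[
\frac1{N^2}\sum_{a,b}\|Q_{ab}\|_p\le\Big(\frac1{N^2}\sum_{a,b}\Tr Q_{ab}^p\Big)^{1/p}\le\ell^5N^{-\epsilon/p}\|\Phi(X)\|_p .
\]
On the same event, $\Phi(X+y\be_a\be_b^*)\le2\Phi(X)$. Put $\Psi:=\Tr\Phi^p\ge1$. The Leibniz rule, H\"older's inequality and the first fact bound $|\partial^4\Psi(X+y\be_a\be_b^*)|$ by $C\ell^{15}\|Q_{ab}\|_p\|\Phi(X)\|_p^{p-1}$. Therefore, for large $N$,
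\begin{equation}\label{eq:fourth}
\frac1{N^2}\sum_{a,b}\sup_{|y|\le N^{-1/4}}\big|\partial^4\Psi(X+y\be_a\be_b^*)\big|\le\Psi(X).
\end{equation}

We now interpolate as in \cite{KY}. For $\theta\in[0,1]$, let $X^\theta$ have i.i.d.\ entries whose law is the mixture of those of $X$ and $X'$, with weights $\theta$ and $1-\theta$. These matrices satisfy Assumption~\ref{ass:iid} uniformly in $\theta$. With $\chi,\chi'$ independent of $X^\theta$,
\[
\frac{\dd}{\dd\theta}\E\Psi(X^\theta)=\sum_{a,b}\E\Big[\Psi\big(X^\theta|_{x_{ab}=\chi/\sqrt N}\big)-\Psi\big(X^\theta|_{x_{ab}=\chi'/\sqrt N}\big)\Big].
\]
Expand both terms to third order around $x_{ab}=0$. The Taylor polynomials cancel in expectation. With very high probability all entries involved are smaller than $N^{-1/3}$, so \eqref{eq:fourth} for $X^\theta$ controls the remainders. The exceptional event is negligible, since the derivatives of $\Psi$ are deterministically bounded by a power of $N$. Thus $|\frac{\dd}{\dd\theta}\E\Psi(X^\theta)|\lesssim\E\Psi(X^\theta)$, and Gronwall's lemma proves Proposition~\ref{prop:zag}. \qed

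\appendix

\section{Optimality: Proof of Theorem \ref{thm:lower}}\label{app:lower}

A single Jordan block forces the factor $1/\delta$ \cite{BKMS}. We couple two short Jordan blocks through many well separated eigenvalues. Each of these contributes about $1/\delta$ to the same matrix entry of its spectral projection.

\subsection{The unperturbed matrix}
Let $\ell:=\log N$ and $\sigma:=\delta/\sqrt N$. Choose a perfect square $n\sim N/\ell^{12}$ and an integer $m$ with $4^m\sim n/\delta$, so that $m\lesssim\ell$. Put
\[
r:=\frac1{\ell\sqrt n},\qquad\alpha:=\frac1{4\sqrt n}.
\]
Let $d_1,\dots,d_n$ form a square grid of spacing $3r$ centered at $1/4$. Let $\mathcal C_k$ be the circle of radius $r$ around $d_k$, and let $\mathcal C:=\bigcup_k\mathcal C_k$. On $\mathcal C$ we have $|z|^{-m}\sim4^m$ and $\sum_k|d_k-z|^{-2}\lesssim\ell/r^2$. Hoeffding's inequality for random signs, with a union bound over a net, shows that there is $\bm s\in\{\pm1\}^n$ with
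\[
\sup_{z\in\mathcal C}\Big|\sum_k\frac{s_k}{d_k-z}\Big|\lesssim\frac\ell r .
\]

Let $J$ be the $m\times m$ matrix with $1/2$ on the superdiagonal and zeros elsewhere. Let $D:=\diag(d_k)$ and $\bm 1:=(1,\dots,1)^{\mathsf T}\in\C^n$. Define
\[
A_0:=\begin{pmatrix}J&\alpha\be_m\bm 1^*&0\\0&D&\alpha\bm s\be_1^*\\0&0&J\end{pmatrix},\qquad A:=A_0\oplus0\in\C^{N\times N}.
\]
Then $\|A\|\le3/4$. Put $n':=n+2m$ and $R_0:=(A_0-z)^{-1}$. On $\mathcal C$ we have $\|(J-z)^{-1}\|_{\HS}\sim2^m$. Block inversion gives
\begin{equation}\label{eq:R0}
\|R_0\|_{\HS}\lesssim\frac\ell{r\delta},\qquad\text{hence}\qquad\sigma\|R_0\|_{\HS}\lesssim\ell^{-4},\qquad z\in\mathcal C .
\end{equation}
The corner entry of $R_0$ is
\[
g_0(z):=(R_0)_{1n'}=\frac{\alpha^24^{1-m}}{z^{2m}}\sum_k\frac{s_k}{d_k-z}.
\]
Its residue at each $d_k$ has modulus $\sim\alpha^24^m\sim1/\delta$.

\subsection{Reduction to a resolvent estimate}
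For a perturbation $E$, put $g(z):=((A+E-z)^{-1})_{1n'}$. Suppose that for each $z\in\mathcal C$, with very high probability,
\begin{equation}\label{eq:pert}
\|(A+E-z)^{-1}\|\le N^C,\qquad|g(z)-g_0(z)|\lesssim\ell^{-2}\|R_0\|_{\HS}\lesssim\frac1{\ell r\delta}.
\end{equation}
By a net argument, the resolvent bound and the final bound then hold on all of $\mathcal C$ simultaneously. The Riesz projection $\mathcal P_k$ of $A+E$ for the disk bounded by $\mathcal C_k$ thus satisfies
\[
|(\mathcal P_k)_{1n'}|=\frac1{2\pi}\Big|\oint_{\mathcal C_k}g(z)\,\dd z\Big|\gtrsim\frac1\delta .
\]
The disks are disjoint, so $\|\sum_kc_k\mathcal P_k\|\le\kappa_V(A+E)$ whenever $|c_k|=1$. Choosing the phases $c_k$ to align the corner entries gives $\kappa_V(A+E)\gtrsim n/\delta$, as required. It remains to prove \eqref{eq:pert}.

\subsection{Gaussian perturbations: Proof of part (i)}
Split $E$ into blocks $E_{ij}$ according to $A=A_0\oplus0$. Condition on $E_{21}$ and $E_{22}$, whose norms are at most $3\delta\le1/10$ with very high probability. Since $|z|\ge1/5$, the Schur complement formula shows that the upper left block of $(A+E-z)^{-1}$ is $R_0(I+E_1B)^{-1}$, where
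\[
E_1:=(E_{11},E_{12}),\qquad B:=\begin{pmatrix}I\\-(E_{22}-z)^{-1}E_{21}\end{pmatrix}R_0 .
\]
By \eqref{eq:R0}, $\vartheta:=\sigma\|B\|_{\HS}\lesssim\ell^{-4}$.

For unit vectors $\bx,\by$, the quantity $\av{\bx,(E_1B)^k\by}^p$ is a homogeneous holomorphic polynomial of degree $kp$ in the Gaussian entries of $E_1$. Its coefficient tensor has Hilbert--Schmidt norm at most $\|B\|_{\HS}^{kp}$. Wick's formula and the Cauchy--Schwarz inequality give
\[
\E|\av{\bx,(E_1B)^k\by}|^{2p}\le(kp)!\,\vartheta^{2kp}.
\]
Take $p:=\lceil\ell\rceil$. By Markov's inequality, $|\av{\bx,(E_1B)^k\by}|\le(\ell^2\vartheta)^k$ for all $1\le k\le p$, with very high probability.

Applied to coordinate vectors, this gives $\|(E_1B)^k\|\le N(\ell^2\vartheta)^k$, and in particular $\|(E_1B)^p\|\le N^{-10}$. Hence
\[
(I+E_1B)^{-1}=\sum_{k<p}(-E_1B)^k+O(N^{-8})
\]
in operator norm. Taking $\bx$ proportional to $R_0^*\be_1$ and $\by=\be_{n'}$ now proves \eqref{eq:pert}.

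\subsection{Arbitrary perturbations: Proof of part (ii)}
First let $E$ be deterministic with $\|E\|\le\delta\le1/N$. Let $U$ be a Haar unitary and put $E':=U^*EU-\av EI$. Then
\[
\kappa_V(UAU^*+E)=\kappa_V(A+E').
\]
For unit vectors $\bx,\by$, the variable $\av{\bx,E'\by}$ is centered and $O(\delta)$-Lipschitz in $U$ for the Hilbert--Schmidt metric. Such functions have Gaussian tails at scale $\delta/\sqrt N$ \cite[Chapter 5]{Mec}. Thus $|\av{\bx,E'\by}|\le\ell\sigma$ with very high probability.

Write $R_A:=(A-z)^{-1}=R_1+R_2$, where $R_1:=0\oplus(D-z)^{-1}\oplus0\oplus(-z^{-1}I)$. Then $\|R_1\|\le1/r$, while $R_2$ has rank at most $2m$ and $\|R_2\|\le\|R_0\|_{\HS}$. Since $\delta/r\le N^{-1/2}$,
\[
\widehat E:=E'(I+R_1E')^{-1}=E'+O(\sigma)
\]
in operator norm.

Let $\Pi$ be the orthogonal projection onto the span of $R_A^*\be_1$, $R_A\be_{n'}$ and the ranges of $R_2$ and $R_2^*$. It is deterministic and has rank $O(\ell)$, so $\|\Pi\widehat E\Pi\|\lesssim\ell^2\sigma$ with very high probability. By \eqref{eq:R0}, $\|R_2\|\,\|\Pi\widehat E\Pi\|\lesssim\ell^{-2}$. Since $R_2=\Pi R_2\Pi$, the series in
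\[
(A+E'-z)^{-1}=R_A-R_A\sum_{k\ge0}\widehat E(-R_2\widehat E)^kR_A
\]
converges. The corner entry of the correction is $O(\ell^2\sigma\|R_0\|^2)=O(\ell^{-2}\|R_0\|)$. This proves \eqref{eq:pert} for $E'$.

The probability bounds are uniform in $E$. If $E$ is random, take $U$ independent of it. By Fubini's theorem, the conclusion holds for the matrix $UAU^*$ with some deterministic $U$. \qed

\begin{thebibliography}{99}

\bibitem{AEK} J. Alt, L. Erd\H{o}s, T. Kr\"uger, Spectral radius of random matrices with independent entries, \emph{Probab. Math. Phys.} 2 (2021).

\bibitem{AEKN} J. Alt, L. Erd\H{o}s, T. Kr\"uger, Yu. Nemish, Location of the spectrum of Kronecker random matrices, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).

\bibitem{BGKS} J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava, Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time, \emph{Found. Comput. Math.} 23 (2023).

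\bibitem{BGKS2} J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava, Overlaps, eigenvalue gaps, and pseudospectrum under real Ginibre and absolutely continuous perturbations, arXiv:2005.08930.

\bibitem{BKMS} J. Banks, A. Kulkarni, S. Mukherjee, N. Srivastava, Gaussian regularization of the pseudospectrum and Davies' conjecture, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{BZ} F. Benaych-Georges, O. Zeitouni, Eigenvectors of non normal random matrices, \emph{Electron. Commun. Probab.} 23 (2018).

\bibitem{BD} P. Bourgade, G. Dubach, The distribution of overlaps between eigenvectors of Ginibre matrices, \emph{Probab. Theory Related Fields} 177 (2020).

\bibitem{CEH} G. Cipolloni, L. Erd\H{o}s, J. Henheik, Eigenstate thermalisation at the edge for Wigner matrices, arXiv:2309.05488.

\bibitem{CEHK} G. Cipolloni, L. Erd\H{o}s, J. Henheik, O. Kolupaiev, Eigenvector decorrelation for random matrices, arXiv:2410.10718.

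\bibitem{CEHS} G. Cipolloni, L. Erd\H{o}s, J. Henheik, D. Schr\"oder, Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices, arXiv:2301.03549.

\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, Mesoscopic central limit theorem for non-Hermitian random matrices, \emph{Probab. Theory Related Fields} 188 (2024).

\bibitem{CEX} G. Cipolloni, L. Erd\H{o}s, Y. Xu, Optimal decay of eigenvector overlap for non-Hermitian random matrices, arXiv:2411.16572.

\bibitem{CEX2} G. Cipolloni, L. Erd\H{o}s, Y. Xu, Universality of extremal eigenvalues of large random matrices, arXiv:2312.08325.

\bibitem{Col} M. J. Colbrook, Deterministic regularisation of the nonsymmetric eigenproblem, arXiv:2611.28614.

\bibitem{Dav} E. B. Davies, Approximate diagonalization, \emph{SIAM J. Matrix Anal. Appl.} 29 (2007).

\bibitem{EJ} L. Erd\H{o}s, H. C. Ji, Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices, \emph{Comm. Pure Appl. Math.} 77 (2024).

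\bibitem{Fyo} Y. V. Fyodorov, On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry, \emph{Comm. Math. Phys.} 363 (2018).

\bibitem{HL} J. Huang, B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, \emph{Probab. Theory Related Fields} 175 (2019).

\bibitem{JSS} V. Jain, A. Sah, M. Sawhney, On the real Davies' conjecture, \emph{Ann. Probab.} 49 (2021).

\bibitem{KY} A. Knowles, J. Yin, Anisotropic local laws for random matrices, \emph{Probab. Theory Related Fields} 169 (2017).

\bibitem{Mec} E. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{Osm} M. Osman, Universality for diagonal eigenvector overlaps of non-Hermitian random matrices, arXiv:2409.16144.

\bibitem{SST} A. Sankar, D. A. Spielman, S.-H. Teng, Smoothed analysis of the condition numbers and growth factors of matrices, \emph{SIAM J. Matrix Anal. Appl.} 28 (2006).

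\bibitem{Smi} R. A. Smith, The condition numbers of the matrix eigenvalue problem, \emph{Numer. Math.} 10 (1967).

\bibitem{vSW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, \emph{Electron. Commun. Probab.} 24 (2019).

\bibitem{TV} T. Tao, V. Vu, Random matrices: the circular law, \emph{Commun. Contemp. Math.} 10 (2008).

\bibitem{Tho} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{Tro} J. A. Tropp, Second-order matrix concentration inequalities, \emph{Appl. Comput. Harmon. Anal.} 44 (2018).

\end{thebibliography}

\end{document}
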